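\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{add}[theorem]{Addendum}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{q}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Partial hyperbolicity in dimension five]{Partially hyperbolic dynamics on simply connected five-manifolds}
\author{Claude}
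\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the connected sum of five copies of $\Sp^2\times\Sp^3$ carries a volume preserving, stably ergodic, partially hyperbolic diffeomorphism. This answers a question of Gogolev, Ontaneda and Rodriguez Hertz, and five is the least possible dimension of a simply connected example. More generally, in every dimension $d\ge5$, every finitely presented group is the fundamental group of a closed manifold with a volume preserving partially hyperbolic flow.
\end{abstract}
\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed manifold $M$ is {\it partially hyperbolic} if $TM$ is the sum of three non-zero continuous invariant subbundles $E^s$, $E^c$, $E^u$ such that, for some Riemannian metric and some $\lambda>1$,
$$
\|Df v^s\|\le\lambda^{-1},\qquad \|Df v^s\|<\|Df v^c\|<\|Df v^u\|,\qquad \lambda\le\|Df v^u\|
$$
whenever $v^s,v^c,v^u$ are unit vectors in these subbundles, based at the same point. We call a flow partially hyperbolic if its time-$t$ map is so for all large $t$.

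It is a basic problem to decide which manifolds carry such dynamics. Burago and Ivanov~\cite{BI} showed that $\Sp^3$ does not. The first simply connected examples are due to Gogolev, Ontaneda and Rodriguez Hertz~\cite{GORH}. Using torus bundles over the Kummer surface, they obtained volume preserving ergodic examples in every dimension $d\ge6$, and they asked whether a simply connected 5-manifold can support a partially hyperbolic diffeomorphism~\cite[Question 1.3]{GORH}. Further constructions have appeared since, both in dimension three~\cite{BGP,BGHP} and in higher dimensions~\cite{Go,GRH}. As far as we know the question has remained open, even for diffeomorphisms that do not preserve volume.

\begin{theorem}[Main Theorem]\label{thm_main}
Let $d\ge5$ and let $G$ be a finitely presented group. There is a closed connected $d$-manifold $M$ with $\pi_1(M)\cong G$ which supports
\begin{enumerate}
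\item a $C^\infty$ volume preserving partially hyperbolic flow with $\dim E^s=\dim E^u=1$;
\item a $C^\infty$ volume preserving partially hyperbolic diffeomorphism which is isotopic to the identity, stably ergodic and Bernoulli.
\end{enumerate}
For $d=5$ and trivial $G$ one can take $M=\#_5(\Sp^2\times\Sp^3)$.
\end{theorem}

\begin{add}[to Theorem~\ref{thm_main}]\label{add_rates}
Given $\sigma>0$, the flow $\psi_t$ can be chosen so that, for some $C$ and all $t\ge0$,
$$
\|D\psi_t|_{E^s}\|,\ \|D\psi_{-t}|_{E^u}\|\le Ce^{-(1-\sigma)t},\qquad \|D\psi_{\pm t}|_{E^c}\|\le Ce^{\sigma t}.
$$
In particular, the examples can be made absolutely partially hyperbolic and center bunched.
\end{add}

\begin{cor}
Closed simply connected $d$-manifolds with a partially hyperbolic diffeomorphism exist if and only if $d\ge5$. The same is true if the diffeomorphism is required to be volume preserving and ergodic.
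\end{cor}

The ``only if'' part was observed in~\cite{GORH}. The definition forces $d\ge3$, and $d=3$ is excluded by~\cite{BI}. For $d=4$ one of the three subbundles would be a line field, whereas the Euler characteristic is at least $2$.

\begin{remark}
For $d\ge10$, partially hyperbolic diffeomorphisms on manifolds with any prescribed fundamental group already follow from~\cite{GORH}, by taking products with 4-manifolds. We are not aware of an earlier partially hyperbolic {\it flow} on a closed simply connected manifold of any dimension.
\end{remark}

Section~\ref{sec_informal} describes the construction and the origins of its ingredients. Sections~\ref{sec_prelim}--\ref{sec_top} carry it out, and the Main Theorem is proved in Section~\ref{sec_proof}.

\section{Informal description of the construction}\label{sec_informal}

Let $k=d-3$ and consider the geodesic flow of a hyperbolic surface $\Sigma$, multiplied by the identity of $\Sp^k$. Over the collar of a closed geodesic $\gamma$, the manifold $T^1\Sigma\times\Sp^k$ is a trivial circle bundle, and the flow commutes with the circle action. When $\gamma$ is very short the fibers are very short. Changing the Euler class of the bundle is then a small perturbation of the derivative of the flow. If the new Euler class takes the value $1$ on some 2-sphere, then the fiber, and hence the periodic orbit over $\gamma$, becomes null-homotopic.

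The change has to be supported inside the collar, and the original base contains no suitable sphere. Most of the work goes into creating one. We take two copies of the system, slit them along a piece of a cross-section and glue them crosswise. The two sides of the slit form the sphere. The edge of the slit becomes a normally hyperbolic invariant submanifold, and we arrange the flow near it so that volume and partial hyperbolicity both survive.

Several ideas are borrowed. Killing the fundamental group of a fiber by an Euler class is the mechanism of~\cite{GORH}, although here the fiber plays a different dynamical role. That a twist along a very short geodesic is almost an isometry is the key observation of Bonatti, Gogolev and Potrie~\cite{BGP}. Regluing a flow along a cross-section while keeping the invariant directions transverse goes back to Franks--Williams~\cite{FW}, Handel--Thurston~\cite{HT} and Goodman~\cite{Goo}; see~\cite{BBY,BGHP} for general forms of this principle.

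\section{Preliminaries on partially hyperbolic flows}\label{sec_prelim}

{\bf Standing assumption.} {\it All flows are $C^\infty$ flows on Riemannian manifolds, possibly non-compact. The length of the generator is bounded away from $0$ and $\infty$, and $\|D\psi_t\|$ is bounded for $|t|\le1$.}

Let $X$ generate the flow $\psi_t$ on $M$. The derivative acts on the normal bundle $Q=TM/\R X$. Along a cross-section we identify $Q$ with the tangent bundle of the cross-section. For $0\le\sigma<1/2$ we say that the flow is {\it of type $\sigma$} if there is an invariant splitting $Q=Q^s\oplus Q^c\oplus Q^u$, with angles bounded away from zero and $\dim Q^s=\dim Q^u=1$, such that
\begin{equation}\label{eq_type}
\|D\psi_t|_{Q^s}\|,\ \|D\psi_{-t}|_{Q^u}\|\le Ce^{-(1-\sigma)t},\qquad \|D\psi_{\pm t}|_{Q^c}\|\le Ce^{\sigma t}
\end{equation}
for $t\ge0$. Write $Q^{cu}=Q^c\oplus Q^u$ and $Q^{cs}=Q^s\oplus Q^c$. We call $Q^u\subset Q^{cu}$ the {\it past flag} and $Q^s\subset Q^{cs}$ the {\it future flag}. Two flags, each consisting of a line in a hyperplane, are {\it transverse} if neither line lies in the hyperplane of the other flag.

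We use the following standard facts; see~\cite[Section 2]{HPS}, \cite[Appendix B]{BDV} and~\cite{CP}.

\begin{enumerate}[(\ref{sec_prelim}.1)]
\item {\it Invariant complements} \cite[Lemma 2.18]{HPS}. Suppose that a linear cocycle over a compact base has a continuous invariant subbundle. If the subbundle dominates the quotient, or is dominated by it, then it has a continuous invariant complement.

\item Suppose that $M$ is closed and the flow is of type $\sigma<\sigma'<1/2$. By (3.1), $\R X$ has invariant complements $E^s$ and $E^u$ in the preimages of $Q^s$ and $Q^u$. Let $E^c$ be the preimage of $Q^c$. These three bundles satisfy~\eqref{eq_type} with $\sigma'$ in place of $\sigma$, so the flow is partially hyperbolic.

\item {\it Cone criterion.} Fix $\sigma<\sigma'<1/2$, the constant $C$, a lower bound on angles and the bounds in the standing assumption. Then there are $t_0,\e_0>0$ with the following property. Suppose that $Q$ has a continuous splitting, not necessarily invariant, with the given bound on angles. Suppose that at each point $D\psi_{t_0}$ is $\e_0$-close to a linear map that respects this splitting and satisfies~\eqref{eq_type} for $t=t_0$. Then the flow is of type $\sigma'$, with uniform constants. Its bundle $Q^s$ (respectively $Q^{cs}$) consists of the vectors whose forward iterates stay in a fixed cone about the corresponding approximate bundle.

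\item The splitting of a flow of type $\sigma$ at a point is determined by the derivative along the orbit segment $[-t,t]$, up to an error which tends to $0$ as $t\to\infty$ and depends only on the constants. Hence the splitting is unique and continuous. Also, a flow on a finite union of compact invariant sets is of type $\sigma$ if it is so on each of them.
\end{enumerate}

From now on we fix $k=d-3\ge2$ and $\sigma\in(0,1/10)$.

\section{A cross-section of the geodesic flow}\label{sec_section}

Let $\HH^2$ be the upper half-plane and let $P=T^1\HH^2\times\Sp^k$, with the product metric and volume. Let $V$ generate the geodesic flow on the first factor. It is of type $0$. The group $\R$ acts freely and properly on $P$ through the dilations of $\HH^2$, and $O(k)$ acts on $\Sp^k$ fixing the poles. We call an object {\it symmetric} if it is invariant under $\R\times O(k)$.

Consider a unit vector at $p+iq$ which does not point straight up, and let $u\in\R$ be the forward endpoint of its geodesic. Put
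$$
b=\frac{u-p}{q},\qquad e^\theta=q(1+b^2),\qquad a=e^{-\theta}u .
$$
Thus $e^\theta$ is the Euclidean diameter of the stable horocycle and $b$ is arc length along it. In the chart $(\theta,a,b)\in\R^3$ the dilations translate $\theta$, the Liouville volume is a constant multiple of $d\theta\,da\,db$, and
$$
V=-\p_\theta+a\p_a-b\p_b .
$$
The future flag of $V$ is $\R\p_b\subset\ker(da+a\,d\theta)$.

The cross-section $S=\{b=1\}\subset P$ corresponds to the horizontal vectors that point to the right. Let $J\colon P\to P$ reflect a vector in the imaginary axis and then reverse it. Then $J_*V=-V$ and $b\circ J=1/b$. On $S$ the map $J$ replaces $a$ by $1-a$ and fixes the other coordinates.

We first give the center direction a weak expansion near one orbit over the imaginary axis, and a weak contraction near the opposite orbit. Near the equator of $\Sp^k$ choose $O(k)$-equivariant coordinates $(r,\varphi)$, $\varphi\in\Sp^{k-1}$, in which the equator is $\{r=0\}$ and the volume is $dr\,d\varphi$. Fix
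\begin{itemize}
\item an $O(k)$-invariant vector field $R$ on $\Sp^k$ which equals $r\p_r$ near the equator and vanishes near the poles;
\item an odd smooth function $\beta$, supported in $[-1/4,1/4]$, with $\beta\ge0$ on $[0,\infty)$ and $\beta(b)=b$ for $|b|\le1/8$;
\item a smooth function $\chi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$.
\end{itemize}
For $A\ge1$ and a positive integer $m$, set
$$
W=\chi(a/A)\big(\beta'(b)R-\beta(b)(\dv R)\,\p_b\big),\qquad V_1=V+\frac1m(W-J_*W).
$$
The field $V_1$ is symmetric and divergence free, and $J_*V_1=-V_1$. It equals $V$ on $\{1/4\le b\le4\}$, and also outside a set which is compact modulo $\R$.

The $C^1$ norm of $W$ is bounded independently of $A$. Indeed, the frame $(V,\p_a,\p_b)$ is invariant under the affine group of $\HH^2$, which is transitive on each level of $b$. So on $\{|b|\le1\}$ we may compute norms in this frame, and the derivatives of $\chi(a/A)$ along it are $(a/A)\chi'$, $\chi'/A$ and $0$. By (3.3) we can {\it fix $m$ so that $V_1$ is of type $\sigma$ for every $A\ge1$}. We also take $m$ so large that $b$ strictly decreases along the orbits in $\{b>0\}$. Then every orbit meets $S$ at most once.

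\begin{lemma}\label{lemma_flags}
There is a neighborhood $\mathcal O$ of the equator, independent of $A$, with the following property. At the points of $S$ over $\mathcal O$ with $|a|\le A/8$, the future flag of $V_1$ is
$$
\R\Big(a\p_a+\frac rm\p_r-\p_\theta\Big)\subset\ker(da+a\,d\theta).
$$
The same statement holds for the past flag, with the coordinate $1-a$ in place of $a$.
\end{lemma}

\begin{proof}
The region $\{0\le b\le1\}$ is forward invariant. There $W$ annihilates $a$ and $\theta$, so $V_1$ preserves $\ker(da+a\,d\theta)$. In the forward invariant region $\{0\le b\le1/8\}$ only the $\p_b$-component of $V_1$ depends on $b$, so $V_1$ preserves $\R\p_b$. By (3.3) these are the bundles $Q^{cs}$ and $Q^s$ in the respective regions.

Where $\chi=1$ and $R=r\p_r$, the equations of motion are
$$
\dot\theta=-1,\quad \dot a=a,\quad \dot b=-b-\beta(b)/m,\quad \dot r=\beta'(b)r/m,\quad\dot\varphi=0 .
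$$
According to them, the passage from $b=1$ to $b=1/8$ takes a constant time, which is at most $\log8$. So they remain valid during the passage if $\mathcal O$ is small and $|a|\le A/8$ initially. The passage translates $\theta$ and multiplies $a$ and $r$ by constants. Hence it preserves the field $a\p_a+\frac rm\p_r-\p_\theta$. On $\{b=1/8\}$ this field is a non-zero multiple of $\p_b$ modulo $V_1$. This proves the first statement, and the second follows by applying $J$.
\end{proof}

Let $\delta>0$ be a small number, to be chosen in Section~\ref{sec_ph}. On $S$ we replace $a$ by the coordinate $x=\delta(1-a)$, and we put
$$
e=x\p_x+\frac rm\p_r-\p_\theta,\qquad \alpha=dx+x\,d\theta .
$$
Let $T_\delta$ be the translation $x\mapsto x-\delta$. Since $x-\delta=-\delta a$, Lemma~\ref{lemma_flags} says that, in its range of validity,
\begin{equation}\label{eq_flags}
\text{the past flag is }\ \R e\subset\ker\alpha,\quad\text{and the future flag is its pullback by }T_\delta .
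\end{equation}

\section{Infinitesimal shears}\label{sec_shear}

Put $\rho=x^2+r^{2m}$. To a function $h=h(\rho)$ we associate the symmetric vector field
$$
F_h=\frac{\p(rh)}{\p r}\,\p_x-\frac{\p(rh)}{\p x}\,\p_r+2m\,x\,h'(\rho)\,\p_\theta .
$$
It is divergence free for $d\theta\,dx\,dr\,d\varphi$, and $F_1=\p_x$. Direct calculation gives
$$
d\rho(F_h)=2xh,\qquad \alpha(F_h)=g(\rho),\quad\text{where } g=h+2m\rho h'.
$$
Also $\alpha(e)=0$, $\iota_e\,d\alpha=\alpha$ and $d\rho(e)=2\rho$. By Cartan's formula,
\begin{equation}\label{eq_lie}
(\mathcal L_{F_h}\alpha)(e)=2\rho g'-g .
\end{equation}
Wherever this quantity is non-zero, a short flow along $F_h$ makes the flag $\R e\subset\ker\alpha$ transverse to itself. Let $h_*(\rho)=(\rho-1)\log|\rho-1|$.

\begin{lemma}\label{lemma_h}
There is a continuous function $h$ on $[0,\infty)$, smooth away from $1$, such that
\begin{enumerate}
\item $h-h_*$ is smooth near $1$;
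\item $h=-1$ for large $\rho$;
\item $2\rho g'-g\ne0$ for all $\rho\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_*=h_*+2m\rho h_*'$. As $\rho\to1$ we have $g_*\sim2m\log|\rho-1|$ and $g_*'\sim2m/(\rho-1)$. Consider the functions $g$, smooth away from $1$, which equal $1$ near $0$, equal $g_*$ near $1$, equal $-1$ near infinity, and satisfy
$$
(\rho-1)(2\rho g'-g)>0\qquad(\rho\ne1).
$$
The inequality says that $g/\sqrt\rho$ has negative derivative on $(0,1)$ and positive derivative on $(1,\infty)$. It holds for $g_*$ near $1$. These functions form a convex set, on which
$$
I(g)=\int_0^\infty\big(g(s^{2m})+1\big)\,ds
$$
is finite and affine.

To obtain a member of this set, pass from $1$ to $g_*$ on a short interval to the left of $1$, and from $g_*$ to $-1$ on a short interval to the right of $1$. Use convex combinations with monotone weights. The inequality is preserved because $g_*<-1$ on these intervals. As the intervals shrink to $1$, the value $I(g)$ tends to $2$. Alternatively, pass from $g_*$ to $-2$, keep the value $-2$ on a very long interval, and then increase monotonically to $-1$. This gives a member with $I(g)<0$. Hence some member has $I(g)=0$.

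For this member define $h(s^{2m})=\frac1s\int_0^sg(v^{2m})\,dv$. Then $h+2m\rho h'=g$, and $h$ equals $1$ near $0$ and $-1$ near infinity. Near $1$ the continuous function $h-h_*$ solves the homogeneous equation, so it is a constant multiple of $\rho^{-1/(2m)}$.
\end{proof}

Fix this $h$, and fix $\rho_0>3$ such that $h=-1$ on $[\rho_0-1,\infty)$. Multiplying the coordinate $r$ by a constant does not affect $r\p_r$, and it changes the expression for the volume only by a constant factor. So we may assume that $\{r^{2m}\le\rho_0\}\subset\mathcal O$. Once $\delta$ is chosen we will take
$$
A=8\big(1+\sqrt{\rho_0}/\delta\big).
$$
Then~\eqref{eq_flags} holds on all of $\{\rho\le\rho_0\}$.

Write $y=\rho-1$, $Z=\{y=0\}\subset S$ and $\Lambda=F_{1-\rho}$. The formulas above give
\begin{equation}\label{eq_Lambda}
dy(\Lambda)=-2xy,\qquad \alpha(\Lambda)|_Z=-2m,\qquad dy(e)|_Z=2 .
\end{equation}
In particular $\Lambda$ is tangent to $Z$ and has no zeros there. Property (1) of $h$ implies that
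\begin{equation}\label{eq_sing}
F_h+\log|y|\,\Lambda\quad\text{extends smoothly across }Z .
\end{equation}

\section{The branched cover}\label{sec_cover}

Let $\zeta=-\log b$. The flow identifies $\{|\zeta|\le1\}\subset P$ with the flow box $S\times[-1,1]$. In this box $V_1=\p_\zeta$, and the volume is a constant multiple of $d\theta\,dx\,dr\,d\varphi\,d\zeta$. All choices in this section are made in these coordinates and are independent of $\delta$.

Take two copies of $P$, slit them along $\{\rho\le1\}\subset S$, and glue them crosswise. The result is a double cover $\widehat P\to P$ branched along $Z$. Use symmetric collar coordinates $(z,y)$, $z\in Z$, on $S$. The smooth structure of $\widehat P$ near $Z$ is given by coordinates $(z,\xi,\eta)$, where
$$
y=\xi\eta,\qquad \zeta=\tfrac12(\xi^2-\eta^2).
$$
The deck involution is $(\xi,\eta)\mapsto(-\xi,-\eta)$. We equip $\widehat P$ with a symmetric metric which is lifted from $P$ outside a small neighborhood of $Z$.

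Choose a smooth symmetric function $\nu>0$ on $P\setminus Z$ which equals $2\sqrt{y^2+\zeta^2}=\xi^2+\eta^2$ near $Z$, and equals $1$ outside $\{|y|,|\zeta|<1/2\}$. The field $\nu V_1$ lifts to a smooth field $V_2$ on $\widehat P$, and near $Z$
$$
V_2=\xi\p_\xi-\eta\p_\eta .
$$
Write the volume of $P$ near $Z$ as $\mu(z,y)\,dz\,dy\,d\zeta$. Divided by $\nu$, it lifts to $\mu(z,\xi\eta)\,dz\,d\xi\,d\eta$. Hence $V_2$ preserves a smooth positive volume on $\widehat P$, which we use from now on.

The field $V_2$ vanishes on $Z$. We now remove these zeros. By~\eqref{eq_Lambda} we can write $\Lambda=\Lambda'-2xy\,\p_y$, where $\Lambda'$ has no $\p_y$-component. Near $Z$ define
$$
U=\Lambda'-x(\xi\p_\xi+\eta\p_\eta),
$$
where $\Lambda'$ and $x$ are evaluated at $(z,\xi\eta)$. This field projects to $\Lambda$ under $(z,\xi,\eta)\mapsto(z,y)$. It is divergence free, because $\Lambda$ is and
$$
\p_\xi(\mu x\xi)+\p_\eta(\mu x\eta)=\p_y(2\mu xy).
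$$

Extend $U$ to a symmetric divergence free field which is invariant under the deck involution and supported over $\{|y|,|\zeta|<1/2\}$. To see that this is possible, note that modulo symmetries a neighborhood of $Z$ is a solid torus. The divergence condition says that a certain 2-form on this solid torus is closed, hence exact. Cut off a primitive, cut off the $\p_\theta$-component, and average over the involution. Fix a small $\e>0$ such that the explicit formulas for $V_2$ and $U$ hold near $\U=\{|\xi|,|\eta|\le\e\}$.

The transition map of $V_2+\delta U$ from $\zeta=-1$ to $\zeta=1$ commutes with the deck involution. So it descends to a partially defined volume preserving map of $S$. Its derivative in $\delta$ at $\delta=0$ is a divergence free field $\overline U$ on $S\setminus Z$. This field is the integral of the projection of $U$ to $S$ along the orbits of $V_2$.

An orbit of $V_2$ with small $|y|\ne0$ spends time $\log(\e^2/|y|)$ in $\U$, and this part contributes $\log(\e^2/|y|)\Lambda$ to the integral. The part before the entrance $\{|\eta|=\e\}$ and the part after the exit $\{|\xi|=\e\}$ contribute terms which are smooth across $y=0$. Here we use that the deck involution exchanges the two faces of the entrance, and also the two faces of the exit. Comparing with~\eqref{eq_sing}, we see that
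$$
F=F_{h+1}-\overline U
$$
is a smooth, symmetric, divergence free field on $S$, supported in $\{\rho<\rho_0\}$.

Let $\omega(\zeta)$ be a bump function with integral $1$, supported in $(1/2,1)$. Our vector field on $\widehat P$ is
$$
X=V_2+\delta\big(U+\omega(\zeta)F\big).
$$
It is smooth, symmetric and divergence free. For small $\delta$, the function $\zeta$ has positive derivative along $X$ in the box away from $Z$, while $X=\delta\Lambda$ on $Z$. So $X$ has no zeros.

Let $K_\delta$ be the transition map of $X$ through the box, viewed as a partially defined map of $S$, and put $H_\delta=T_\delta\circ K_\delta$. Since $F_{h+1}=F_h+\p_x$, we have
\begin{equation}\label{eq_first_order}
H_\delta=id+\delta F_h+O(\delta^2)
\end{equation}
in the $C^1$ sense, uniformly on each set $\{\rho\le\rho_0,\ |y|\ge y_0\}$ with $y_0>0$.

\section{Partial hyperbolicity on the branched cover}\label{sec_ph}

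\begin{prop}\label{prop_model}
For all sufficiently small $\delta>0$, the flow of $X$ is of type $2\sigma$.
\end{prop}

The proof rests on the following transversality statement.

\begin{lemma}\label{lemma_trans}
For all sufficiently small $\delta>0$, the map $K_\delta$ takes the past flag of $V_1$ to a flag transverse to the future flag of $V_1$, at every point of its domain.
\end{lemma}

\begin{proof}
On $\{\rho\ge\rho_0\}$ the map $K_\delta$ is the identity, and the two flags of $V_1$ are transverse. On $\{\rho\le\rho_0\}$, by~\eqref{eq_flags}, we must show that
$$
\alpha(DH_\delta\,e)\ne0\qquad\text{and}\qquad\alpha(DH_\delta^{-1}e)\ne0 .
$$
All constants below are independent of $\delta$.

Near $Z$ write $H_\delta=\Phi^+\circ\Psi\circ\Phi^-$, where $\Psi$ is the passage through $\U$. We use $(z,y)$ as coordinates on the entrance and exit faces. The maps $\Phi^\pm$ are smooth across $Z$ and are $O(\delta)$-close to the identity in the $C^1$ topology.

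Inside $\U$ the point $(z,y)$ moves along $\delta\Lambda$. Hence $\Psi(w)=\Lambda^{\tau(w)}(w)$, where $\Lambda^s$ is the flow of $\Lambda$ and $\tau/\delta$ is the passage time. Let $y$ and $y'$ be the values of $\xi\eta$ at the entrance and at the exit. The function $\log|\xi/\eta|$ grows at the constant rate $2$, and so
$$
\tau=\frac\delta2\log\frac{\e^4}{|yy'|},\qquad \log|y'|=\log|y|-2\int_0^\tau x(\Lambda^sw)\,ds .
$$
Therefore
$$
\tau=\delta\log\frac{\e^2}{|y|}+\delta\int_0^\tau x(\Lambda^sw)\,ds .
$$
For small $\delta$ this gives $0\le\tau\le2\delta\log(1/|y|)$. Differentiating it, and using $\|D\Lambda^s\|\le e^{Cs}$, we get
$$
d\tau=-\delta\big(1+O(\delta)\big)\frac{dy}{y}+O(\delta\tau e^{C\tau}).
$$

Put $e^-=\Phi^-_*e=e+O(\delta)$ and $\alpha^+=(\Phi^+)^*\alpha=\alpha+O(\delta)$. Then
$$
\alpha(DH_\delta\,e)=\alpha^+(D\Lambda^\tau e^-)+d\tau(e^-)\,\alpha^+(\Lambda).
$$
Since $\alpha(e)=0$, the first term is $O\big((\delta+\tau)e^{C\tau}\big)$. By~\eqref{eq_Lambda}, both $dy(e^-)$ and $\alpha^+(\Lambda)$ are bounded away from zero. For small $\delta$ we have $e^{C\tau}\le|y|^{-1/2}$. Thus, for some $c,C'>0$,
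$$
|\alpha(DH_\delta\,e)|\ge\delta\left(\frac{c}{|y|}-C'\,\frac{1+\log(1/|y|)}{|y|^{1/2}}\right).
$$
This is positive for $0<|y|\le2y_0$, where $y_0>0$ does not depend on $\delta$. The same calculation applies to $H_\delta^{-1}$, with $y'$ and $-\Lambda$ in place of $y$ and $\Lambda$.

For small $\delta$ the remaining points satisfy $|\rho-1|\ge y_0$. There~\eqref{eq_lie} and~\eqref{eq_first_order} give
$$
\alpha(DH_\delta^{\pm1}e)=\pm\delta(2\rho g'-g)+O(\delta^2).
$$
By Lemma~\ref{lemma_h} and compactness, this does not vanish when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_model}]
Let $\B\subset\widehat P$ be the preimage of $\{\rho\le\rho_0\}\times[-1,1]$. It is compact modulo $\R$, and outside it $X$ is the lift of $V_1$. Each orbit visits $\B$ during at most one interval of time. This interval is finite unless the orbit lies in the stable or the unstable manifold of $Z$. In $\U$ these manifolds are $W^s=\{\xi=0\}$ and $W^u=\{\eta=0\}$, and they meet only in $Z$.

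Along $Z$ the splitting
$$
Q=\R\p_\eta\oplus(TZ/\R X)\oplus\R\p_\xi
$$
is invariant. Its exponential rates are $-1+O(\delta)$, $O(\delta)$ and $1+O(\delta)$, so it satisfies~\eqref{eq_type} for small $\delta$.

\smallskip
{\it The flags.} On an orbit outside $W^u$, define the past flag by taking that of $V_1$ before the orbit enters $\B$ and transporting it by the flow. On $W^u\cap\U$ take $\R\p_\xi\subset TW^u$ modulo $X$, and transport it to the rest of $W^u$. This flag is invariant because on $\{\eta=0\}$ the motion of $z$ does not depend on $\xi$. Define the future flag in the same way, using $\R\p_\eta\subset TW^s$ on $W^s$.

The two flags are transverse everywhere. Off $W^s\cup W^u$ this follows from Lemma~\ref{lemma_trans}, and on $Z$ it is clear. Consider a point of $W^s$ on the entrance of $\U$. There $\p_\eta$ is a non-zero multiple of $\Lambda$ modulo $X$, so the future flag is $\R\Lambda\subset\ker dy$. The past flag is $O(\delta)$-close to $\R e\subset\ker\alpha$. They are transverse by~\eqref{eq_Lambda}. The same argument applies to $W^u$ at the exit. We now fix $\delta$.

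\smallskip
{\it Continuity on $\B$.} The past flag is clearly continuous on $\B\setminus W^u$. For $W^u$ we use the usual inclination argument. Since the splitting along $Z$ is dominated, narrow cones about its bundles $Q^u$ and $Q^{cu}$ extend to cone fields which are forward invariant in a neighborhood of $Z$. On a fundamental domain of $W^s\setminus Z$, which is compact modulo $\R$, the past flag is transverse to the future flag. So it enters these cones after a bounded time, and the same is true on all nearby orbits.

Now let points of $\B\setminus W^u$ converge to a point of $W^u$ near $Z$. Their past flags have stayed in the cones for times that tend to infinity. Hence every limit flag stays in the cones along the whole backward orbit. The only flag with this property is $\R\p_\xi\subset TW^u$. Thus the past flag is continuous on $\B$, and likewise so is the future flag.

\smallskip
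{\it The estimates.} Let $Q^u$ and $Q^s$ be the lines of the two flags, and let $Q^c$ be the intersection of their hyperplanes. By compactness modulo $\R$, the angles of this splitting are bounded below on $\B$.

After an orbit leaves $\B$, its future flag is that of $V_1$. Its past flag starts uniformly transverse to the future flag, and stays so because $V_1$ is of type $\sigma$. Consequently the derivatives on $Q^s$, $Q^c$ and $Q^u$ are comparable to those on $Q^s$, $Q^{cs}/Q^s$ and $Q/Q^{cs}$. The latter are the same as for $V_1$. Hence~\eqref{eq_type} holds on this part of the orbit, with a uniform constant. The same reasoning applies before the orbit enters $\B$, and on orbits that miss $\B$.

By continuity of the splitting, \eqref{eq_type} holds with $2\sigma$ along orbit segments in a small neighborhood $\U'=\{|\xi|,|\eta|\le\e'\}$ of $Z$. The time that an orbit spends in $\B\setminus\U'$ is uniformly bounded. So every orbit segment is a concatenation of at most five segments, on each of which the required estimates hold with a uniform constant.
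\end{proof}

\section{Twisting along a short geodesic}\label{sec_twist}

The field $X$ is now fixed. The quotient $\A=T^1\HH^2/\R$ is an open annulus. Choose an equivariant identification $T^1\HH^2=\A\times\R$. It induces an identification $\widehat P=B\times\R$, where $B=\widehat P/\R$. We keep the notation $\p_\theta$ for the generator of the $\R$-action, and we write
$$
X=\overline X+j\,\p_\theta .
$$
Here $\overline X$ is a volume preserving vector field on $B$ and $j$ is a function on $B$.

Identify $\Sp^k/O(k)$ with $[-1,1]$ by the height function. The 3-manifold $\X=B/O(k)$ is obtained from two copies of $\A\times[-1,1]$ by slitting them along the disk $\{x^2+r^{2m}\le1\}$ and gluing crosswise. The preimage of this disk is a 2-sphere $S_0$. It divides $\X$ into two halves, each of which is $\A\times[-1,1]$ with a ball removed.

Let $\Gamma\subset\X$ be an arc which joins the two copies of $\A\times\{-1\}$ and crosses $S_0$ once. In each half we take it to be a vertical segment from the removed ball to $\A\times\{-1\}$. Cut the trivial circle bundle over $\X$ along the lateral boundary of a thin tube $\DD^2\times\Gamma$, and reglue it by a degree one map $\p\DD^2\to\R/\Z$. The new principal bundle has Euler number $\pm1$ on $S_0$. Give it a connection which is the trivial one outside the tube.

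Pull this bundle back to $B$, and let $\varpi$ be its curvature. This is a compactly supported 2-form on $B$. For $\ell>0$, rescale the fibers to $\R/\ell\Z$. We obtain a bundle $L_\ell\to B$ with a connection form $\Theta$ such that $\Theta(\p_\theta)=1$ and $d\Theta=\ell\varpi$. Define
$$
X_\ell=(\text{horizontal lift of }\overline X)+j\,\p_\theta .
$$
This field preserves the product of $\Theta$ with the volume form of $B$. Outside a compact subset of $B$ which does not depend on $\ell$, the pair $(L_\ell,X_\ell)$ coincides with two copies of $(P/\ell\Z,V)$, and the volumes agree.

For $i=1,2$, let $\Sigma_i$ be a closed oriented hyperbolic surface or orbifold, and let $Y_i=T^1\Sigma_i$. Suppose that $\Sigma_i$ contains a simple closed geodesic $\gamma_i$ of length $\ell$ whose $w$-neighborhood is an embedded annulus without cone points. The unit tangent bundle of this collar is $\A_w\times\R/\ell\Z$, where the compact annuli $\A_w$ exhaust $\A$ as $w\to\infty$.

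For large $w$, remove $\A_w\times\R/\ell\Z\times\Sp^k$ from each $Y_i\times\Sp^k$, and insert the corresponding part of $L_\ell$. We obtain a closed manifold $M(\Sigma_1,\Sigma_2)$ of dimension $k+3$. It has an action of $O(k)$ and a volume preserving flow which commutes with this action. The flow is generated by $X_\ell$ on the inserted part and by $V$ elsewhere.

\begin{prop}\label{prop_closed}
There are $\ell_0,w_0>0$ such that the flow on $M(\Sigma_1,\Sigma_2)$ is of type $3\sigma$ whenever $\ell\le\ell_0$ and $w\ge w_0$.
\end{prop}

\begin{proof}
The connection identifies each tangent space of $L_\ell$ with a fiber of $TB\oplus\R$, and hence with a tangent space of $\widehat P$. This identification takes $X_\ell$ to $X$. Use it to transfer the metric and the invariant splitting of $X$ to $L_\ell$. This makes sense because the splitting is unique, hence $\R$-invariant.

The flows of $X_\ell$ and $X$ cover the same flow $\overline\psi_t$ on $B$. Since $\mathcal L_{X_\ell}\Theta=dj+\ell\,\iota_{\overline X}\varpi$, a vector $v$ with projection $\bar v$ satisfies
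$$
\Theta(D\psi_tv)=\Theta(v)+\int_0^t\big(dj+\ell\,\iota_{\overline X}\varpi\big)(D\overline\psi_s\bar v)\,ds .
$$
For $X$ the same formula holds with $\ell=0$. So for each fixed $t$ the two derivatives differ by $O(\ell)$, uniformly on $B$.

Take $t_0$ and $\e_0$ from (3.3), for the rates $2\sigma<3\sigma$ and for constants that are valid, with room to spare, for both $X$ and $V$. A point far out in $B$ lies in the middle of a long orbit segment of $V$. By (3.4), the splitting of $X$ therefore converges to that of $V$ at infinity in $B$.

Interpolate between the two splittings over $\A_{w_1+1}\setminus\A_{w_1}$, and use the splitting of $V$ beyond this region. If $w_1$ is large, $w\ge w_1+t_0+2$ and $\ell$ is small, we get a continuous splitting on $M(\Sigma_1,\Sigma_2)$ that satisfies the hypothesis of (3.3).
\end{proof}

\section{The topology of the examples}\label{sec_top}

Let $N=M(\Sigma_1,\Sigma_2)/O(k)$. This is a compact oriented 4-manifold with four boundary components, one for each pole in each of the two copies. We have
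\begin{equation}\label{eq_spin}
M(\Sigma_1,\Sigma_2)=(N\times\Sp^{k-1})\cup(\p N\times\DD^k)=\p(N\times\DD^k).
\end{equation}
As $k\ge2$, it follows that $\pi_1(M(\Sigma_1,\Sigma_2))=\pi_1(N)$. For an immersed closed curve $\gamma$ in a surface, we write $\dot\gamma$ for its tangent lift to the unit tangent bundle.

\begin{lemma}\label{lemma_pi1}
The inclusions of the boundary components $Y_i\times\{1\}$ induce an isomorphism
$$
\pi_1(Y_1)/\ncl{\dot\gamma_1}\ *\ \pi_1(Y_2)/\ncl{\dot\gamma_2}\ \cong\ \pi_1(N).
$$
\end{lemma}

\begin{proof}
The circle bundle over $S_0$ is a 3-sphere which divides $N$ into two parts $N_1$ and $N_2$. So $\pi_1(N)=\pi_1(N_1)*\pi_1(N_2)$.

In each half of $\X$, the removed ball together with the tube forms an indentation of $\A\times[-1,1]$ from below. Outside the tube the bundle was not changed. Hence the part of $N_i$ outside the tube is a copy of $Y_i\times[-1,1]$. The rest of $N_i$ is a solid torus times an interval, attached along a torus times an interval.

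The fundamental group of this torus is generated by the fiber and by a constant section over $\p\DD^2$. In $Y_i$ the fiber is freely homotopic to $\dot\gamma_i^{\pm1}$, and the section is null-homotopic. The meridian of the solid torus is the section plus or minus the fiber. By van Kampen's theorem, $\pi_1(N_i)=\pi_1(Y_i)/\ncl{\dot\gamma_i}$.
\end{proof}

We will need an elementary relation. Draw a pair of pants in the plane, with all three boundary curves oriented counterclockwise. Let $\mathsf z$ be the class of the fiber of its unit tangent bundle. In the planar trivialization, each boundary curve has turning number one. So the tangent lifts $\mathsf a,\mathsf b$ of the inner curves and the tangent lift $\mathsf c$ of the outer curve satisfy
\begin{equation}\label{eq_pants}
\mathsf c=\mathsf{abz}^{-1}.
\end{equation}

\begin{lemma}\label{lemma_orbifold}
For every $\ell>0$ there is a closed oriented hyperbolic orbifold $\Sigma_*$ with a simple closed geodesic $\gamma$ of length $\ell$ such that $\dot\gamma$ normally generates $\pi_1(T^1\Sigma_*)$. The width of the collar of $\gamma$ tends to infinity as $\ell\to0$.
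\end{lemma}

\begin{proof}
Take a hyperbolic quadrilateral with three right angles and one angle $\pi/3$. Let the two sides away from the acute vertex have lengths $\ell/2$ and $w$, where $\sinh(\ell/2)\sinh w=1/2$; see~\cite[Section 2.3]{Bu}. Double it along all sides except the one of length $\ell/2$. We get a disk with cone points of orders $2$ and $3$ and with geodesic boundary of length $\ell$. This boundary has collars of every width less than $w$. Let $\Sigma_*$ be the union of two such disks along their common boundary $\gamma$.

The unit tangent bundle of each disk has fundamental group
$$
\langle\mathsf a,\mathsf b,\mathsf z\mid \mathsf a^2=\mathsf b^3=\mathsf z\rangle,
$$
where $\mathsf a$ and $\mathsf b$ are the tangent lifts of small loops about the cone points. By~\eqref{eq_pants}, killing $\dot\gamma$ imposes $\mathsf{ab}=\mathsf z=\mathsf a^2$. Then $\mathsf a=\mathsf b$ and $\mathsf a^2=\mathsf a^3$, so the group dies. The groups of the two halves generate $\pi_1(T^1\Sigma_*)$.
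\end{proof}

\begin{prop}\label{prop_sc}
Let $\ell$ be small. Then $M=M(\Sigma_*,\Sigma_*)$ is simply connected. If $k=2$, then $M$ is diffeomorphic to $\#_5(\Sp^2\times\Sp^3)$. If $k\ge3$, then $H_2(M)=\Z^2$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lemma_pi1} and~\ref{lemma_orbifold}, both $N$ and $M$ are simply connected. The flow descends to a non-singular flow on $N$ tangent to the boundary, so $\chi(N)=0$. Since $\p N$ has four components, duality gives $H_3(N)\cong H^3(N)\cong\Z^3$. Therefore $H_2(N)$ is torsion free of rank $2$.

By~\eqref{eq_spin}, the inclusion of $M$ in $N\times\DD^k$ is onto on homology. The sequence of this pair and duality yield an exact sequence
$$
0\to H^{k+1}(N)\to H_2(M)\to H_2(N)\to0 .
$$
Hence $H_2(M)$ is $\Z^5$ for $k=2$ and $\Z^2$ for $k\ge3$.

Let $k=2$. The fixed set of a reflection in $O(2)$ is the double of $N$. It is connected and invariant under the flow. Along it, the reflection acts on each of the line bundles $E^s$ and $E^u$ by a constant sign. Over the north pole the flow is the unmodified geodesic flow, so both signs are $+$. Thus $E^s$, $E^u$ and the flow direction are three independent line fields tangent to $N$.

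It follows that $TN$ is a sum of line bundles, and these are trivial because $N$ is simply connected. So $M=\p(N\times\DD^2)$ is spin. By Smale's theorem~\cite{Sm}, a closed simply connected spin 5-manifold with $H_2\cong\Z^n$ is diffeomorphic to $\#_n(\Sp^2\times\Sp^3)$.
\end{proof}

\section{Proof of the Main Theorem~\ref{thm_main}}\label{sec_proof}

For the trivial group, the flow is provided by Propositions~\ref{prop_closed} and~\ref{prop_sc}. For a general group we kill several periodic orbits, each over its own ball in $\Sp^k$.

\subsection{The curves}
As in Gompf's construction of symplectic manifolds~\cite{Gom}, we encode $G$ by curves on a surface. Choose a finite presentation with at least two generators, in which each relator is a non-empty word containing no generator twice. To obtain one, replace each occurrence of a letter in a relator by a new generator, and add a relator that identifies the new generator with the old one.

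Let $\Sigma$ bound a handlebody with one handle for each generator, and let $Y=T^1\Sigma$. Each relator is represented by an essential simple closed curve on $\Sigma$. Indeed, run once over each handle involved, and join the pieces by disjoint arcs on the central sphere. These arcs exist because their endpoints lie on pairwise distinct holes.

Add to these curves a pants decomposition of $\Sigma$ which contains the meridians of the handles and consists of curves that bound disks in the handlebody. Call all these curves $c_1,\dots,c_n$. They are allowed to intersect one another. We have $\pi_1(\Sigma)/\ncl{c_1,\dots,c_n}\cong G$. By~\eqref{eq_pants}, the fiber of $Y$ lies in the normal closure of the tangent lifts. Hence
$$
\pi_1(Y)/\ncl{\dot c_1,\dots,\dot c_n}\cong G .
$$

\subsection{The flow}
For each $i$ choose a hyperbolic metric $g_i$ on $\Sigma$ in which $c_i$ is a geodesic of length $\ell$. By the collar lemma~\cite[Chapter 4]{Bu} and Lemma~\ref{lemma_orbifold}, Proposition~\ref{prop_closed} applies to $M((\Sigma,g_i),\Sigma_*)$ when $\ell$ is small.

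Let $O\subset\Sp^k$ be a small open ball about the north pole, near whose closure nothing was modified. Put
$$
\Pi_i=M((\Sigma,g_i),\Sigma_*)\setminus(Y\times O).
$$
This is a compact invariant set with boundary $Y\times\Sp^{k-1}$. Near the boundary the flow and the volume are products. The manifold $\Pi_i$ is obtained from the decomposition~\eqref{eq_spin} by omitting one of the four components of $\p N\times\DD^k$. So Lemmas~\ref{lemma_pi1} and~\ref{lemma_orbifold} give
$$
\pi_1(\Pi_i)=\pi_1(Y)/\ncl{\dot c_i}.
$$
The map from $\pi_1(Y\times\Sp^{k-1})$ to this group is the projection to $\pi_1(Y)$ followed by the quotient map.

Choose disjoint closed balls $\Delta_1,\dots,\Delta_n\subset\Sp^k$. The space of hyperbolic metrics on $\Sigma$ is path connected. So there is a smooth family of hyperbolic metrics, parametrized by $\Sp^k$, which equals $g_i$ near $\Delta_i$. Regard $Y$ as the bundle of tangent rays of $\Sigma$. The geodesic flows of the family then define a flow on $Y\times\Sp^k$, which is fiberwise Anosov in the sense of~\cite{FG}.

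This flow is of type $0$. Indeed, the fiberwise stable and unstable bundles have rates $-1$ and $1$, and the flow acts trivially on $Q/(Q^s\oplus Q^u)=T\Sp^k$. Applying (3.1) to $Q/Q^s$ and to $Q/Q^u$ produces the center bundle. The flow preserves the product of the fiberwise Liouville volume with any volume form on $\Sp^k$.

Identify a neighborhood of $\Delta_i$ with a neighborhood of $\Sp^k\setminus O$, and choose the volume form on the parameter sphere to agree with these identifications. Replace each $Y\times\Delta_i$ by $\Pi_i$. We obtain a closed $d$-manifold $M$ with a smooth volume preserving flow. It is a union of $n+1$ compact invariant sets of type $3\sigma$, so it is of type $3\sigma$ by (3.4).

The fundamental group of $\Sp^k\setminus\bigcup\Delta_i$ is trivial for $k\ge3$. For $k=2$ it is generated by the boundary circles, which die in the $\Pi_i$. By van Kampen's theorem,
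$$
\pi_1(M)=\pi_1(Y)/\ncl{\dot c_1,\dots,\dot c_n}\cong G .
$$
By (3.2) the flow is partially hyperbolic, and it satisfies the estimates of Addendum~\ref{add_rates} with $4\sigma$ in place of $\sigma$. Since $\sigma$ was arbitrary, this proves part (1) and the Addendum.

\subsection{Ergodicity}
We use a theorem of Avila, Crovisier and Wilkinson~\cite[Theorem A$'$]{ACW}. It states that, on a compact connected manifold, the space of $C^2$ volume preserving partially hyperbolic diffeomorphisms contains a $C^1$ open and dense subset of Bernoulli diffeomorphisms.

Apply it near the time-$t$ map of our flow, for large $t$. The $C^\infty$ volume preserving diffeomorphisms are $C^1$ dense among the $C^1$ ones~\cite{Av}. So this open set contains a $C^\infty$ diffeomorphism $f$ arbitrarily $C^1$ close to the time-$t$ map. Then $f$ is partially hyperbolic, Bernoulli, stably ergodic and isotopic to the identity. This proves part (2). \qed

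\section{Final remarks}

\subsection{2-connected examples}
A 2-connected example of dimension $26$ is given in~\cite{GORH}. We obtain one in every dimension at least $8$. Let $k\ge3$ and let $M$ be as in Proposition~\ref{prop_sc}. Take the principal $\mathbb T^2$-bundle over $M$ whose Euler classes form a basis of $H^2(M)=\Z^2$. By the homotopy exact sequence, its total space is 2-connected, and it has dimension $k+5$. The horizontal lift of the flow preserves volume and acts isometrically on the vertical bundle. So it is partially hyperbolic, by the argument of (3.2).

\subsection{Ergodicity of the flows}
The flows themselves are not ergodic, since they contain invariant open sets of the form $Y\times(\text{ball})$. Only the perturbed diffeomorphisms are claimed to be ergodic.

\subsection{Smaller manifolds}
The sphere $\Sp^5$ supports no partially hyperbolic diffeomorphism~\cite{GORH}. The corresponding problem for $\Sp^7$, raised in the same paper, is not settled here: our way of killing a periodic orbit creates homology in degree two. In dimension five the simplest remaining case is the following.

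\begin{q}
Does $\Sp^2\times\Sp^3$ support a partially hyperbolic diffeomorphism?
\end{q}

\end{document}
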